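\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,array}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\def\lm{\lambda}
\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\R{\mathbf R}
\def\C{\mathbf C}
\def\F{\mathbf F}
\def\K{\mathbf K}
\def\GG{\mathbf G}
\def\Fp{\mathbb F_p}
\def\He{\mathcal H}
\def\Lev{\mathcal K}
\def\E{\mathcal E}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\Div}{Div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

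\title[Multiplicities of Hecke eigenvalues]
{A weight-independent bound for multiplicities of Hecke eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S_k(N)$ be the space of cusp forms of weight $k$ for $\Gamma_0(N)$
and let $n>1$ be prime to $N$. We prove that the multiplicity of every
eigenvalue of the Hecke operator $T_n$ on $S_k(N)$ is bounded by a
constant depending only on $N$ and $n$. The trace formula gives only
$O(k/\log k)$. For definite groups of any rank, we improve the trivial
bound for these multiplicities by a factor equal to the least nonzero
coordinate of the highest weight. The proof compares Weyl modules of
different highest weights and follows $p$-adic leading terms from one
module to another.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G$ be a split semisimple group scheme of adjoint type over $\Z$,
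with a fixed split maximal torus and a Borel subgroup containing it.
We write $\omega_1,\ldots,\omega_r$ for the fundamental weights, $\rho$
for their sum and $X^+$ for the set of dominant weights in the root
lattice. For $\lm=\lm_1\omega_1+\cdots+\lm_r\omega_r\in X^+$, let
$\Delta(\lm)$ be the Weyl module and $e^+_\lm$ a highest weight vector
in it. Its ground field always has characteristic zero, so $\Delta(\lm)$
is irreducible. The {\it support} of $\lm$ is $\{i\mid\lm_i\ne0\}$.
We call $\lm$ {\it faithful} if its support meets every component of the
Dynkin diagram, and then put
$$
m(\lm):=\min\{\lm_i\mid\lm_i\ne0\}.
$$

For $N\ge1$ and even $k\ge2$, let $S_k(N)$ be the space of holomorphic
cusp forms of weight $k$ for $\Gamma_0(N)$. The Hecke operators $T_n$
with $n$ prime to $N$ commute and are self-adjoint on it. The level $N$
stays fixed, so $\dim S_k(N)$ grows linearly in $k$.

How large can an eigenspace of $T_n$ be when $k$ grows? For $N=1$,
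Maeda's conjecture~\cite{HM} predicts that the eigenvalues of $T_2$ are
simple. For a prime $\ell\nmid N$, the equidistribution theorems
of~\cite{Serre} and~\cite{CDF} show that the multiplicities of $T_\ell$
are $o(k)$. Murty and Sinha~\cite{MS} obtained $O(k/\log k)$, and to our
knowledge this is the best earlier bound valid for all $N$, $\ell$ and
all eigenvalues. More is known about an eigenvalue that does not move
with $k$. For a fixed nonzero eigenvalue, Calegari observed that a bound
follows from the theory of forms of finite slope. The eigenvalue $0$ was
treated by Sardari~\cite{Sardari} and by Calegari and Sardari~\cite{CS}.

Theorem~\ref{A} in Section~\ref{statements} bounds all multiplicities by
a constant independent of the weight and of the eigenvalue. It follows
that the Hecke field of a newform has bounded degree over the field
generated by one coefficient. It also follows that mass equidistribution
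in level one holds for the eigenfunctions of a single Hecke operator,
see Section~\ref{consequences}. Theorem~\ref{B} is a counterpart for
definite groups of arbitrary rank. We do not compute the constants, and
we do not prove the simplicity predicted by Maeda's conjecture.

Both theorems are reduced to Theorem~\ref{C}, a statement about Weyl
modules, which is proved in Section~\ref{bound}. The guiding idea is
taken from Shchigolev~\cite{Shchigolev}. To show that a vector of a Weyl
module is nonzero, he changes the highest weight by maps
$d^{\,\lm+\mu}_\mu:\Delta(\lm+\mu)\to\Delta(\lm)$ that commute with the
lowering operators, corrects the other operators by a twist, and follows
an extremal term. We use the transposes of these maps to place the duals
of the Weyl modules in one polynomial ring. The twist is congruent to
$1$ modulo an auxiliary prime $p$, and this makes our estimate of
extremal terms independent of $\lm$. The terms that can occur in a kernel
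are then counted by moving them to a larger highest weight.

Several other ingredients have a history. Iwasawa algebras were brought
to the weight aspect by Marshall~\cite{Marshall}. The closest results are
those of Fu~\cite{Fu} and of Guerrero S\'anchez and Souza~\cite{GS}.
They estimate the kernel of one fixed operator on $\Delta(\lm)$ when all
factors of $G$ have type $A_1$, and~\cite{GS} conjectures such estimates
for every $G$. Their constants depend on the operator. This is not enough
here, because the eigenvalue moves with the weight. The passage to a
$p$-adic group and to a skew field follows~\cite{FL} and~\cite{GS}.
Lemma~\ref{corner} plays the part taken in~\cite{Fu} by the faithfulness
theorem, for which see also Ardakov and Wadsley~\cite{AW}. Expansion at
a $p$-adic generic point comes from Dwork and Robba~\cite{DR}, and our
staircases are a $p$-adic variant of Vinberg's essential monomials,
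see~\cite{FFL}.

The recurring symbols are collected in Section~\ref{notations}.

\section{Statements and reformulations}\label{statements}

\subsection{Statements}

\begin{main}\label{A}
Let $N\ge1$ and let $I$ be a finite set of positive integers prime
to $N$. There is a constant $C=C(N,I)$ such that
$$
\dim\ker\Bigl(\sum\nolimits_{n\in I}c_nT_n\Bigm|S_k(N)\Bigr)\le C
$$
for every even $k\ge2$ and all complex numbers $c_n$ that are not all
zero.
\end{main}

Now let $\GG$ be a connected semisimple group of adjoint type over $\Q$
such that $\GG(\R)$ is compact. We identify $\GG_\C$ with $G_\C$ for a
suitable $G$. Let $\GG_f$ be the group of points of $\GG$ over the finite
adeles and $\Lev=\prod_\ell\Lev_\ell$ a compact open subgroup. Fix a
finite set $\Sigma$ of primes at which $\Lev_\ell$ is hyperspecial. Let
$\He$ be the convolution algebra of compactly supported complex
functions on $\GG_f$ that are bi-invariant under $\Lev$ and vanish
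outside $\Lev\prod_{\ell\in\Sigma}\GG(\Q_\ell)$. Here $\Lev$ has
volume~$1$. The algebra $\He$ acts on the space of algebraic modular
forms~\cite{Gross}
$$
M_\lm:=\{f:\GG_f/\Lev\to\Delta(\lm)\mid
f(\gamma g)=\gamma f(g)\text{ for }\gamma\in\GG(\Q)\}
$$
by $(Tf)(g)=\sum_{h\in\GG_f/\Lev}T(h)f(gh)$. The trivial bound for any
subspace of $M_\lm$ is $O(\dim\Delta(\lm))$.

\begin{main}\label{B}
For every finite-dimensional subspace $\He_0\subset\He$, there is a
constant $C$ such that
$$
\dim\ker(T\mid M_\lm)\le C\,\frac{\dim\Delta(\lm)}{m(\lm)}
$$
for all nonzero $T\in\He_0$ and all faithful $\lm\in X^+$.
\end{main}

Taking $\He_0$ to be spanned by the identity and a nonscalar $T$, we
obtain this bound for all eigenspaces of $T$ at once.

{\it Example.} Let $\GG=\GG_1\times\GG_1$, where $\GG_1$ has type $A_1$,
with the same level and the same weight $2k\omega_1$ on both factors.
The kernel of $T\otimes1-1\otimes T$ contains $f\otimes f$ for each
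eigenform $f$ on $\GG_1$. Its dimension is therefore at least a constant
times $k$ for large $k$. So the order of the bound in Theorem~\ref{B}
cannot be lowered in general.

Let $A$ be a $w'\times w$ matrix over the complex group algebra of the
abstract group $G(\C)$. It acts on columns, and we set
$$
\kappa_\lm(A):=
\frac{\dim\ker\bigl(A:\Delta(\lm)^w\to\Delta(\lm)^{w'}\bigr)}
{\dim\Delta(\lm)}.
$$
The same notation is used for other algebras acting on Weyl modules.

\begin{definition}
The matrix $A$ is thin if $\kappa_{2k\rho}(A)\to0$ as $k\to\infty$.
\end{definition}

\begin{main}\label{C}
Let $\E$ be a finite-dimensional space of $w'\times w$ matrices over the
complex group algebra of $G(\C)$. There is a constant $C$ such that
$\kappa_\lm(A)\le C/m(\lm)$ for all thin $A\in\E$ and all faithful
$\lm\in X^+$.
\end{main}

{\it Example.} Let $g\in{\rm PGL}_2(\C)$ have order $2$ and let $\E$ be
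spanned by $1$ and $g$. Then $\kappa_{2k\rho}(1\pm g)\to1/2$. Thus the
word ``thin'' cannot be replaced by ``nonzero''.

\subsection{Reformulation for cusp forms}
In this subsection, $G={\rm PGL}_2$ and $\Gamma=\Gamma_0(N)$. Let
$\Div^0$ be the group of divisors of degree zero on $\mathbf P^1(\Q)$.
We put
$$
\Delta_k:=\Delta((k-2)\omega_1)
={\rm Sym}^{k-2}\C^2\otimes{\det}^{1-k/2},\qquad
\Symb_k:=\Hom_\Gamma(\Div^0,\Delta_k).
$$
For $n$ prime to $N$, an operator $\tau_n$ on $\Symb_k$ is given by
$(\tau_n\Phi)(D)=\sum_gg^{-1}\Phi(gD)$. The sum is over the integer
matrices $g=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$
with $ad=n$ and $0\le b<d$.

\begin{proposition}[\cite{Manin}, {\cite[Chapter 8]{Shimura}}]\label{ES}
${}$
\begin{enumerate}
\item The $\Z[\Gamma]$-module $\Div^0$ is finitely presented.
\item There is a surjection $\Symb_k\to S_k(N)\oplus S_k(N)$ that takes
each $\tau_n$ to $n^{1-k/2}T_n$. The dimension of its kernel is at most
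the number $c(N)$ of cusps of $\Gamma$.
\end{enumerate}
\end{proposition}

The surjection is the map onto parabolic cohomology followed by the
Eichler--Shimura isomorphism. The antiholomorphic summand is isomorphic
to $S_k(N)$ as a Hecke module, because the eigenvalues are real.

\begin{proposition}[{\cite[\S3]{Serre}}]\label{equi}
Let $\ell_1,\ldots,\ell_v$ be distinct primes not dividing $N$. As
$k\to\infty$ through even integers, the joint eigenvalues of the
operators $\ell_i^{(1-k)/2}T_{\ell_i}$ on $S_k(N)$ become
equidistributed for an absolutely continuous probability measure on
$[-2,2]^v$.
\end{proposition}

\begin{lemma}\label{redA}
Theorem~\ref{C} implies Theorem~\ref{A}.
\end{lemma}
\begin{proof}
Take a finite presentation of $\Div^0$ with generators $D_1,\ldots,D_w$.
The map $\Phi\mapsto(\Phi(D_i))_i$ identifies $\Symb_k$ with the kernel
on $\Delta_k^w$ of the relation matrix $B_0$. Write each divisor $gD_i$
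occurring in $\tau_n$ as a $\Z[\Gamma]$-combination of the generators.
This shows that $\tau_n$ is the restriction of a matrix $B_n$ over the
group algebra of ${\rm PGL}_2(\Q)$. None of these matrices depends
on $k$. For $y=(y_n)_{n\in I}\in\C^I$, put
$$
A_y:=\begin{pmatrix}B_0\\ \sum_ny_nB_n\end{pmatrix},\qquad
e_k(y):=\dim\ker\Bigl(\sum\nolimits_ny_nn^{1-k/2}T_n\Bigm|S_k(N)\Bigr).
$$
The matrices $A_y$ span a finite-dimensional space.
Proposition~\ref{ES}(ii) gives
\begin{equation}\label{sandwich}
2e_k(y)\le\dim\ker(A_y\mid\Delta_k^w)\le2e_k(y)+c(N).
\end{equation}
For the left inequality, note that the kernel and the cokernel of an
endomorphism have the same dimension, and compare cokernels.

Fix $y\ne0$. The operator $n^{(1-k)/2}T_n$ is a product of Chebyshev
polynomials in the operators $\ell^{(1-k)/2}T_\ell$, where $\ell\mid n$.
These products do not depend on $k$ and are linearly independent for
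distinct $n$. Hence $e_k(y)$ counts the joint eigenvalues lying in the
zero set of a fixed nonzero polynomial. This set is closed and has
measure zero, so $e_k(y)=o(k)$ by Proposition~\ref{equi}. By the right
inequality in~\eqref{sandwich}, the matrix $A_y$ is thin.

Theorem~\ref{C} and the left inequality now give
$2e_k(y)\le C(k-1)/(k-2)$ for all $k\ge4$ and all $y\ne0$. Since $C$
does not depend on $y$, we may substitute $y_n=c_nn^{k/2-1}$. The weight
$k=2$ is covered by enlarging the constant.
\end{proof}

\subsection{Reformulation for definite groups}
For $T\in\He$, put $T^*(h):=\overline{T(h^{-1})}$. We use the Satake
transform and the spherical Plancherel formula in the following form.

\begin{proposition}[\cite{Macdonald}, see also {\cite[\S\S2--3]{ST}}]
\label{Pl}
There are a compact torus $\Theta$, an absolutely continuous probability
measure $\sigma$ on $\Theta$ and an injective algebra homomorphism
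$T\mapsto\widehat T$ from $\He$ to the trigonometric polynomials on
$\Theta$ such that $\widehat{T^*}=\overline{\widehat T}$ and
$T(1)=\int\widehat T\,d\sigma$.
\end{proposition}

\begin{lemma}\label{redB}
Theorem~\ref{C} implies Theorem~\ref{B}.
\end{lemma}
\begin{proof}
The group $\GG(\Q)$ is discrete and cocompact in $\GG_f$,
see~\cite{Gross}. Let $g_1,\ldots,g_w$ represent
$\GG(\Q)\backslash\GG_f/\Lev$ and let $\Gamma_j$ be the finite group
$\GG(\Q)\cap g_j\Lev g_j^{-1}$. Evaluation at the points $g_j$ identifies
$M_\lm$ with $\bigoplus_j\Delta(\lm)^{\Gamma_j}$. Then $T$ acts by the
matrix $B_T$ with entries
$$
(B_T)_{ij}=\frac1{|\Gamma_j|}\sum\nolimits_{\gamma\in\GG(\Q)}
T(g_i^{-1}\gamma g_j)\,\gamma.
$$
These sums are finite. The identity of $\He$ gives a projection $\Pi$ of
$\Delta(\lm)^w$ onto $M_\lm$, and $B_T=\Pi B_T\Pi$. So
$\ker(T\mid M_\lm)$ is the kernel of the matrix
$A_T:=\left(\begin{smallmatrix}1-\Pi\\B_T\end{smallmatrix}\right)$.
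For $T\in\He_0$, these matrices span a finite-dimensional space. It
remains to show that $A_T$ is thin for $T\ne0$.

By Weyl's formula, $\Delta(2k\rho)$ has character
$\prod_{\alpha>0}(e^{-k\alpha}+\cdots+e^{k\alpha})$. An element
$\gamma\ne1$ of $\GG(\R)$ is conjugate to an element of the torus on
which all roots have modulus $1$. Some root is different from $1$ there,
since $G$ is adjoint. Hence
$\tr(\gamma\mid\Delta(2k\rho))=o(\dim\Delta(2k\rho))$. Taking the trace
of $B_S$, we obtain
\begin{equation}\label{traces}
\lim_{k\to\infty}\frac{\tr(S\mid M_{2k\rho})}{\dim\Delta(2k\rho)}
=c\,S(1),\qquad c:=\sum\nolimits_j|\Gamma_j|^{-1},
\end{equation}
for every $S\in\He$.

A Hermitian inner product on $\Delta(\lm)$ invariant under $\GG(\R)$
gives an $L^2$ inner product on $M_\lm$. For it, the adjoint of $T$ is
$T^*$ and the norm of $T$ is at most $\|T\|_{L^1}$. Let $\sigma_k$ be the
counting measure of the eigenvalues of $T^*T$ on $M_{2k\rho}$, divided by
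$\dim\Delta(2k\rho)$. All $\sigma_k$ are supported in one compact
interval. By~\eqref{traces} and Proposition~\ref{Pl}, their moments tend
to those of the image of $c\sigma$ under $|\widehat T|^2$. So they tend
weakly to this image. It has no atom at $0$, as $\widehat T\ne0$.
Therefore $\kappa_{2k\rho}(A_T)=\sigma_k(\{0\})\to0$.
\end{proof}

\subsection{Consequences of Theorem~\ref{A}}\label{consequences}
For a normalized newform $f=\sum a_n(f)q^n$, let $\Q_f$ be the field
generated by its coefficients.

\begin{corollary}\label{mult}
Let $n>1$ be prime to $N$. There is a constant $C=C(N,n)$ such that, for
every even $k$,
\begin{enumerate}
\item every eigenvalue of $T_n$ on $S_k(N)$ has multiplicity at most $C$;
\item $T_n$ has at least $C^{-1}\dim S_k(N)$ distinct eigenvalues on
$S_k(N)$;
\item $[\Q_f:\Q(a_n(f))]\le C$ for every normalized newform
$f\in S_k(N)$.
\end{enumerate}
\end{corollary}
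\begin{proof}
Part (i) is Theorem~\ref{A} for $I=\{1,n\}$. Part (ii) follows because
$T_n$ is diagonalizable. The Galois conjugates of $f$ over $\Q(a_n(f))$
are linearly independent and lie in one eigenspace of $T_n$, which
gives (iii).
\end{proof}

Let $\mathcal Y$ be the quotient of the upper half-plane by
${\rm SL}_2(\Z)$, with its hyperbolic probability measure $dv$. For
$\psi\in C_c^\infty(\mathcal Y)$, it is known that
\begin{equation}\label{que}
\max_{f,f'}\,\Bigl|\int_{\mathcal Y}\psi\,f\overline{f'}\,({\rm Im}\,z)^k\,dv
-\delta_{f,f'}\int_{\mathcal Y}\psi\,dv\Bigr|\to0\qquad(k\to\infty),
\end{equation}
where $f,f'$ run over an orthonormal basis of $S_k(1)$ consisting of
eigenforms of all Hecke operators. The case $f=f'$ is due to Holowinsky
and Soundararajan~\cite{HS}, and the case $f\ne f'$ to
Constantinescu~\cite{Constantinescu} and Huang~\cite{Huang}.

\begin{corollary}
Fix $n>1$. For $k$ in an infinite set of weights, let $F_k\in S_k(1)$ be
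an eigenfunction of the single operator $T_n$ with
$\int_{\mathcal Y}|F_k|^2({\rm Im}\,z)^k\,dv=1$. Then the measures
$|F_k|^2({\rm Im}\,z)^k\,dv$ tend weakly to $dv$.
\end{corollary}
\begin{proof}
By Corollary~\ref{mult}(i), we have $F_k=\sum_fc_ff$ with at most $C$
nonzero terms and $\sum_f|c_f|^2=1$. Expand $|F_k|^2$ and
apply~\eqref{que} to each of the at most $C^2$ terms.
\end{proof}

\section{Bound for thin matrices}\label{bound}

\subsection{Iwasawa algebras}\label{iwasawa}
We fix a prime $p\ge3$ that is large for $G$ and an algebraic closure
$\F$ of $\Q_p$, with $|p|=1/p$. From now on, Weyl modules are taken
over $\F$. Put $H:=G(\Z_p)$ and let $H_h$ be the kernel of reduction
modulo $p^h$. For large $p$, the group $H_1$ is uniform, and $H/H_1$ acts
faithfully by conjugation on $H_1/H_2\cong{\rm Lie}(G_{\Fp})$. We set
$$
\Lambda:=\F\otimes_{\Z_p}\Z_p[[H]],\qquad
\Lambda_1:=\F\otimes_{\Z_p}\Z_p[[H_1]].
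$$
The elements of these algebras are bounded measures, and they act on
$\Delta(\lm)$ by integration. We fix a set $\mathcal T\ni1$ of
representatives of $H/H_1$, so that
$\Lambda=\bigoplus_{g\in\mathcal T}\Lambda_1g$. The following facts are
taken from~\cite[Chapter 7]{DDMS}.
\begin{itemize}
\item[\bf($\Lambda$-1)] The graded ring of $\Fp[[H_1]]$ for the powers of
the augmentation ideal is the symmetric algebra of $H_1/H_2$. The class
of $g\in H_1\setminus H_2$ corresponds to the initial form of $g-1$.
\item[\bf($\Lambda$-2)] The ring $\Z_p[[H_1]]$ is left and right
Noetherian.
\end{itemize}
A nonzero element of $\Lambda_1$ has coefficients in a finite extension
of $\Q_p$. After scaling, it is integral and has a nonzero reduction.
So ($\Lambda$-1) shows that $\Lambda_1$ is a domain. The next lemma is
the standard argument for crossed products with an outer action.

\begin{lemma}\label{ideal}
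Every nonzero two-sided ideal of $\Lambda$ contains a nonzero element
of $\Lambda_1$.
\end{lemma}
\begin{proof}
Take a nonzero element $z=\sum_{g\in\mathcal T}z_gg$ of the ideal with
the least number of nonzero coefficients $z_g\in\Lambda_1$. Multiplying
by an element of $H$, we may assume that $z_1\ne0$. For
$y\in\Lambda_1$, the element $z_1yz-zyz_1$ lies in the ideal and has
fewer nonzero coefficients. So it vanishes, that is,
$$
z_1\,y\,z_g=z_g\,(gyg^{-1})\,(gz_1g^{-1})\qquad(g\in\mathcal T).
$$
Suppose that $z_g\ne0$. Scale $z_1$ and $z_g$ so that they are integral
with nonzero reductions. Then reduce and take initial forms, which lie in
a commutative domain by ($\Lambda$-1). The choice $y=1$ shows that $g$
fixes the initial form of $z_1$. The choices $y=g'-1$ with
$g'\in H_1\setminus H_2$ then show that $g$ acts trivially on $H_1/H_2$.
Hence $g=1$ and $z\in\Lambda_1$.
\end{proof}

\subsection{Twisting factors}\label{twisting}
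We fix a set $J\subset\{1,\ldots,r\}$ meeting every component of the
Dynkin diagram, and consider weights with support $J$. Let $P$ be the
standard parabolic subgroup whose Levi factor has the simple roots
outside $J$. Let $U^-$ be the unipotent radical of the opposite parabolic
subgroup. A product of root subgroups gives an isomorphism of
$\Z$-schemes $u:\mathbb A^d\to U^-$, and multiplication
$U^-\times P\to G$ is an open immersion. We write $x=(x_1,\ldots,x_d)$
for the coordinates.

A weight $\lm\in X^+$ with support $J$ extends to a character of $P$, by
which $P$ acts on $e^+_\lm$. Since $U^-P$ is dense in $G$, the map
$$
\Delta(\lm)^*\to\F[x],\qquad \beta\mapsto\beta\bigl(u(x)e^+_\lm\bigr),
$$
is injective. Its image is denoted by $\nabla(\lm)$. These spaces have
the following properties.
\begin{itemize}
\item[\bf($\nabla$-1)] $1\in\nabla(\lm)$ and
$\nabla(\lm)\nabla(\lm')\subset\nabla(\lm+\lm')$.
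\item[\bf($\nabla$-2)] There is an integer $c_J\ge1$ such that
$\mu:=c_J\sum_{i\in J}\omega_i$ belongs to $X^+$ and
$x_1,\ldots,x_d\in\nabla(\mu)$.
\end{itemize}
Indeed, $1$ comes from the coordinate of $e^+_\lm$. The rule for products
comes from the homomorphism
$\Delta(\lm+\lm')\to\Delta(\lm)\otimes\Delta(\lm')$ that sends
$e^+_{\lm+\lm'}$ to $e^+_\lm\otimes e^+_{\lm'}$. In particular
$\nabla(\lm)\subset\nabla(\lm+\lm')$, and this inclusion is the transpose
of the map $d^{\,\lm+\lm'}_{\lm'}$ of~\cite[\S2.2]{Shchigolev}. For
($\nabla$-2), recall that $\Delta(\lm)^*$ is the space of sections of an
ample line bundle on $G/P$. The section $1$ is nonzero exactly on the
open cell. So any regular function on the cell belongs to $\nabla(n\lm)$
for large $n$. We apply this to a multiple $\lm$ of
$\sum_{i\in J}\omega_i$.

Let $\K$ be the completion of $\F(x)$ for the Gauss norm. Its value group
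is $p^\Q$. Its valuation ring contains the $p$-adic completion
$\mathcal O$ of $\Z_p[x]$. For $g\in H_1$, the point
$gu(x)\in G(\mathcal O)$ is congruent to $u(x)$ modulo $p$. As $p$ lies
in the Jacobson radical of $\mathcal O$, this point belongs to the open
subscheme $U^-P$. Thus there is a unique factorization
$$
gu(x)=u(x+\xi_g)\,\pi_g,\qquad
\xi_g\in p\,\mathcal O^d,\quad\pi_g\in P(\mathcal O),\quad
\pi_g\equiv1\pmod p.
$$
We call $j_\lm(g):=\lm(\pi_g)$ the {\it twisting factor}. It takes the
place of the twisting operators of~\cite[\S2.4]{Shchigolev}. We have
\begin{itemize}
\item[\bf(j-1)] $\xi_g$ and $j_\lm(g)$ depend continuously on $g$, and
$|j_\lm(g)-1|\le1/p$ for all $\lm$;
\item[\bf(j-2)] the transpose of $g$ sends $f\in\nabla(\lm)$ to
$j_\lm(g)f(x+\xi_g)$;
\item[\bf(j-3)] the map $H_1\to\K^d$, $g\mapsto\xi_g$, is injective.
\end{itemize}
Continuity holds because the factorization modulo $p^h$ depends only on
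$gH_h$. The rest of (j-1) and (j-2) is read off from the factorization.
To prove (j-3), suppose that $\xi_g=\xi_{g'}$. The fixed locus of
$g^{-1}g'$ in $G/P$ is closed and defined over $\Q_p$. It contains the
point $u(x)P$, whose coordinates are algebraically independent over
$\Q_p$. So it is all of $G/P$. The adjoint group $G$ acts faithfully on
$G/P$ in characteristic zero, because $P$ contains no simple factor.
Hence $g=g'$.

\subsection{Staircases}\label{staircases}
Let $t=(t_1,\ldots,t_d)$ be new variables and $e_1,\ldots,e_d$ the
standard basis of $\Z^d$. For $a\in\Z_{\ge0}^d$, we put
$|a|:=a_1+\cdots+a_d$ and $t^{(a)}:=\prod_it_i^{a_i}/a_i!$. Choose real
numbers $s_1,\ldots,s_d$ such that
$$
1<s_i<p^{1/4}\quad\text{and}\quad
1,\log_ps_1,\ldots,\log_ps_d\text{ are linearly independent over }\Q,
$$
and put $s^a:=\prod_is_i^{a_i}$. The numbers $s^a$ lie in distinct cosets
of $p^\Q$.

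\begin{definition}
For a nonzero $\phi=\sum_a\phi_at^{(a)}\in\K[t]$, put
$\|\phi\|:=\max_a|\phi_a|s^{-a}$, and let $\lead(\phi)$ be the unique $a$
at which the maximum is attained. For a finite-dimensional $\F$-subspace
$W\subset\F[x]$, let $\widetilde W\subset\K[t]$ be the $\K$-span of the
polynomials $f(x+t)$ with $f\in W$. The staircase of $W$ is
$$
\St(W):=\{\lead(\phi)\mid0\ne\phi\in\widetilde W\}.
$$
\end{definition}

The rule $c\otimes f\mapsto c\,f(x+t)$ is an isomorphism of $\K$-algebras
$\K\otimes_\F\F[x]\to\K[t]$. Therefore
$\dim_\K\widetilde W=\dim_\F W$.

\begin{lemma}\label{size}
The set $\St(W)$ has exactly $\dim W$ elements.
\end{lemma}
\begin{proof}
Nonzero multiples of polynomials with distinct leading exponents have
distinct norms. Such polynomials are therefore linearly independent, and
$|\St(W)|\le\dim W$.

Conversely, consider the coefficient matrix of a basis of $\widetilde W$,
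with columns indexed by exponents. Choose a set $S$ of $\dim W$ columns
for which the absolute value of the minor, multiplied by
$\prod_{a\in S}s^{-a}$, is maximal. This choice remains maximal after a
change of basis. There is a basis $(\phi^a)_{a\in S}$ with
$\phi^a_{a'}=\delta_{a,a'}$ for $a'\in S$. For $a'\notin S$, the
coefficient $\phi^a_{a'}$ is, up to sign, the minor of this basis on
$(S\setminus\{a\})\cup\{a'\}$. Maximality gives
$|\phi^a_{a'}|s^{-a'}\le s^{-a}$. So $\lead(\phi^a)=a$ for every
$a\in S$.
\end{proof}

\begin{lemma}\label{down}
If $a\in\St(W)$ and $a_i>0$, then $a-e_i\in\St(W)$.
\end{lemma}
\begin{proof}
The derivation $\partial/\partial x_i$ does not increase the Gauss norm
on $\F[x]$. By the quotient rule, it does not increase it on $\F(x)$
either, so it extends to $\K$ with the same property. Let it act on the
coefficients of the elements of $\K[t]$. The operator
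$\partial/\partial t_i-\partial/\partial x_i$ sends $c\,f(x+t)$ to
$-(\partial c/\partial x_i)f(x+t)$, and therefore preserves
$\widetilde W$.

Take $\phi\in\widetilde W$ with $\lead(\phi)=a$. The polynomial
$\partial\phi/\partial t_i=\sum_{a'}\phi_{a'+e_i}t^{(a')}$ has leading
exponent $a-e_i$ and norm $s_i\|\phi\|$. The norm of
$\partial\phi/\partial x_i$ is at most $\|\phi\|$, which is smaller. So
their difference also has leading exponent $a-e_i$.
\end{proof}

{\it Example.} Let $G={\rm PGL}_2$. Then $d=1$ and $\nabla(2k\omega_1)$
consists of the polynomials of degree at most $2k$. By
Lemmas~\ref{size} and~\ref{down}, we have
$\St(W)=\{0,\ldots,\dim W-1\}$ for every $W$. To bound $\dim W$, it is
enough to exclude one small exponent from $\St(W)$.

\subsection{Comparison of weights}
For $d>1$, one excluded exponent only keeps a staircase close to the
coordinate hyperplanes. We count the points on these hyperplanes by
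changing the highest weight.

\begin{lemma}\label{face}
Let $\lm\in X^+$ have support $J$. For each $i=1,\ldots,d$, we have
$$
\bigl|\{a\in\St(\nabla(\lm))\mid a_i=0\}\bigr|
\le(1+c_J)^d\,\frac{\dim\Delta(\lm)}{m(\lm)}.
$$
\end{lemma}
\begin{proof}
Put $q:=m(\lm)$ and take $\mu$ as in ($\nabla$-2). The space
$\widetilde{\nabla(\mu)}$ contains $1$ and $x_i+t_i$, and hence $t_i$.
By ($\nabla$-1), multiplication by $t^{(ne_i)}$ maps
$\widetilde{\nabla(\lm)}$ into $\widetilde{\nabla(\lm+q\mu)}$ for
$n=0,\ldots,q$.

Let $\phi\in\widetilde{\nabla(\lm)}$ have leading exponent $a$ with
$a_i=0$. Then
$$
t^{(ne_i)}\phi=\sum\nolimits_{a'}\binom{a'_i+n}{n}\phi_{a'}\,t^{(a'+ne_i)}.
$$
All the binomial coefficients have absolute value at most $1$, and the
one with $a'=a$ equals $1$. So the product has leading exponent $a+ne_i$.
Distinct pairs $(a,n)$ give distinct exponents. By Lemma~\ref{size}, the
number of exponents $a$ in question is at most
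$\dim\Delta(\lm+q\mu)/(q+1)$.

Each coordinate of $q\mu$ is at most the corresponding coordinate of
$c_J\lm$. When $\lm$ is replaced by $\lm+q\mu$ in Weyl's dimension
formula, only $d$ factors change, and each is multiplied by at most
$1+c_J$. Hence $\dim\Delta(\lm+q\mu)\le(1+c_J)^d\dim\Delta(\lm)$.
\end{proof}

\subsection{Action of a measure}
For $\nu\in\Lambda_1$, let $W(\nu,\lm)\subset\nabla(\lm)$ be the kernel
of the transpose of $\nu$. Its dimension equals that of the kernel of
$\nu$ on $\Delta(\lm)$. We need the following form of the
Stone--Weierstrass theorem.

\begin{proposition}[\cite{Kaplansky}]\label{SW}
Let $Z$ be a profinite space. A $\K$-algebra of continuous functions
$Z\to\K$ that contains the constants and separates points is uniformly
dense in the algebra of all such functions.
\end{proposition}

\begin{lemma}\label{corner}
Let $E\subset\Lambda_1$ be a finite-dimensional $\F$-subspace. There is a
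number $L$ with the following property. For every nonzero $\nu\in E$ and
every $\lm\in X^+$ with support $J$, there is $b\in\Z_{\ge0}^d$ such that
$|b|\le L$ and $b\notin\St(W(\nu,\lm))$.
\end{lemma}
\begin{proof}
{\it Step 1: choice of test polynomials.}
Enlarging $E$, we may assume that it is spanned by a finite-dimensional
$\Q_p$-subspace $E_0$ of $\Q_p\otimes\Z_p[[H_1]]$. The module
$E_0\cap\Z_p[[H_1]]$ is the unit ball of a norm on $E_0$, so it has a
finite $\Z_p$-basis $\nu_1,\ldots,\nu_v$. The reductions of these
measures are linearly independent in $\Fp[[H_1]]$. They are then already
linearly independent in $\Fp[H_1/H_h]$ for some $h$.

By (j-1), (j-3) and Proposition~\ref{SW}, for every coset
$O\in H_1/H_h$ there is a polynomial $\psi_O\in\K[t]$ such that
\begin{equation}\label{test}
|\psi_O(\xi_g)-1_O(g)|\le1/p\qquad(g\in H_1),
\end{equation}
where $1_O$ is the characteristic function. Put
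$\Psi:=\max_O\|\psi_O\|$. These choices involve neither $\nu$ nor $\lm$.

{\it Step 2: a functional vanishing on the kernel.}
Let $\nu=\sum_iy_i\nu_i\ne0$ and $W:=W(\nu,\lm)$. After scaling,
$\max_i|y_i|=1$. Then $|\int\theta\,d\nu|\le\sup|\theta|$ for every
continuous $\theta:H_1\to\K$. By the choice of $h$, we have $|\nu(O)|=1$
for some coset $O$. Define a $\K$-linear functional on $\K[t]$ by
$$
\eta(\phi):=\int_{H_1}j_\lm(g)\,\phi(\xi_g)\,d\nu(g).
$$
By (j-2), it vanishes on $f(x+t)$ for $f\in W$, and hence on
$\widetilde W$. By (j-1) and~\eqref{test}, we have
$|\eta(\psi_O)-\nu(O)|\le1/p$. Thus
\begin{equation}\label{unit}
|\eta(\psi_O)|=1.
\end{equation}

{\it Step 3: the extremal term of $\eta$.}
Put $\eta_a:=\eta(t^{(a)})$. The coordinates of $\xi_g$ have absolute
value at most $1/p$, and $|n!|\ge p^{-n/(p-1)}\ge p^{-n/2}$. Therefore
$$
|\eta_a|s^a\le p^{-|a|}\,p^{|a|/2}\,p^{|a|/4}=p^{-|a|/4}.
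$$
These numbers tend to zero. They are not all zero by~\eqref{unit}, and
the nonzero ones are distinct. So they attain their maximum at a unique
exponent $b$. For any nonzero $\phi$, we have
\begin{equation}\label{pairing}
\eta(\phi)=\sum\nolimits_a\eta_a\phi_a,\qquad
|\eta_a\phi_a|=(|\eta_a|s^a)(|\phi_a|s^{-a})\le|\eta_b|s^b\,\|\phi\|.
\end{equation}
For $\phi=\psi_O$, this gives $1\le p^{-|b|/4}\Psi$. Hence
$|b|\le L:=4\log_p\Psi$.

Finally, suppose that $\lead(\phi)=b$. Then the inequality
in~\eqref{pairing} is an equality for $a=b$ and is strict for all other
$a$. So $\eta(\phi)\ne0$ and $\phi\notin\widetilde W$. This proves that
$b\notin\St(W)$.
\end{proof}

\begin{corollary}\label{scalar}
Let $E\subset\Lambda_1$ be a finite-dimensional $\F$-subspace. There is a
constant $C(E)$ such that $\kappa_\lm(\nu)\le C(E)/m(\lm)$ for all
nonzero $\nu\in E$ and all faithful $\lm\in X^+$.
\end{corollary}
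\begin{proof}
There are finitely many supports, so we may fix the support $J$ of $\lm$.
Put $W:=W(\nu,\lm)$ and take $b$ from Lemma~\ref{corner}. Let
$a\in\St(W)$. If $a_i\ge b_i$ for all $i$, then Lemma~\ref{down} would
give $b\in\St(W)$. Hence $a_i<b_i$ for some $i$. By the same lemma,
$a-a_ie_i$ belongs to $\St(W)\subset\St(\nabla(\lm))$.
Lemmas~\ref{size} and~\ref{face} now yield
$$
\dim W\le\sum_{i=1}^db_i\,\bigl|\{a\in\St(\nabla(\lm))\mid a_i=0\}\bigr|
\le L(1+c_J)^d\,\frac{\dim\Delta(\lm)}{m(\lm)}.
$$
\end{proof}

\subsection{Proof of Theorems A, B and C}
We pass from $\C$ to $\F$ by the following embedding theorem.

\begin{proposition}[\cite{Cassels}]\label{embedding}
Let a finitely generated field of characteristic zero and a finite set of
its nonzero elements be given. For infinitely many primes $p$, the field
has an embedding into $\Q_p$ that takes these elements to units
of $\Z_p$.
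\end{proposition}

\begin{proof}[Proof of Theorem~\ref{C}]
Only finitely many elements of $G(\C)$ occur in the matrices of $\E$.
Apply Proposition~\ref{embedding} to the field generated by their
coordinates. For some $p$ as large as Section~\ref{iwasawa} requires, it
has an embedding into $\Q_p$ that takes all these elements into $H$. The
embedding extends to an isomorphism of abstract fields $\C\to\F$. Weyl
modules are defined over $\Q$, so this isomorphism preserves the numbers
$\kappa_\lm$. We may therefore assume that $\E$ is a finite-dimensional
$\F$-space of matrices over $\Lambda$.

We prove by Noetherian induction that every Zariski closed subset
$Y\subset\E$ has a constant that works for all thin matrices in $Y$. It
suffices to treat an irreducible $Y$ and to find a constant for some
nonempty open subset of it. Put
$$
R:=\F[Y]\otimes_\F\Lambda,\qquad R_1:=\F[Y]\otimes_\F\Lambda_1.
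$$
An element $z\in R$ is a regular map $A\mapsto z(A)$ from $Y$ to a
finite-dimensional subspace of $\Lambda$. If $z\ne0$, then it is nonzero
on a nonempty open subset. Since $Y$ is irreducible and $\Lambda_1$ is a
domain, $R_1$ is a domain. It is the directed union of the rings
$S\otimes_{\Z_p}\Z_p[[H_1]]$, where $S$ runs over the finitely generated
$\Q_p$-subalgebras of $\F[Y]$. These rings are Noetherian by
($\Lambda$-2) and Hilbert's basis theorem. Hence $R_1$ is a left and
right Ore domain. Let $Q$ be its skew field of fractions.

Let $\mathcal A$ be the matrix over $R$ given by $\mathcal A(A)=A$, and
consider the left $R$-module
$$
M:=R^{1\times w}/R^{1\times w'}\mathcal A.
$$
We write $\varepsilon_1,\ldots,\varepsilon_w$ for the images of the
standard rows. The module $M$ is finitely generated over $R_1$.

{\it Case 1: $Q\otimes_{R_1}M=0$.}
Each $\varepsilon_i$ is killed by a nonzero element of $R_1$. Taking a
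common left multiple, we find a nonzero $\nu\in R_1$ that kills all of
them. Thus $\mathcal B\mathcal A$ is the scalar matrix $\nu$ for some
matrix $\mathcal B$ over $R$. For $A\in Y$, the kernel of $A$ on
$\Delta(\lm)^w$ is therefore contained in $(\ker\nu(A))^w$. All the
elements $\nu(A)$ lie in one finite-dimensional subspace
$E\subset\Lambda_1$. On the open set where $\nu(A)\ne0$,
Corollary~\ref{scalar} gives $\kappa_\lm(A)\le wC(E)/m(\lm)$.

{\it Case 2: $Q\otimes_{R_1}M\ne0$.}
There is a nonzero $R_1$-linear map $M\to Q$. Multiplying it on the right
by a common denominator of its values on generators, we obtain a nonzero
$R_1$-linear map $\chi:M\to R_1$. Define
$$
\chi':M\to R,\qquad
\chi'(v):=\sum\nolimits_{g\in\mathcal T}g^{-1}\chi(gv).
$$
Each summand depends only on the coset of $g$, so $\chi'$ commutes
with $H$. It is $R_1$-linear, because $H$ normalizes $R_1$. Hence it is
$R$-linear. It is nonzero, because $R=\bigoplus_gg^{-1}R_1$. So the
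column $z$ with entries $z_i:=\chi'(\varepsilon_i)$ is nonzero and
satisfies $\mathcal Az=0$.

Choose $i$ with $z_i\ne0$, and let $A$ belong to the open set where
$z_i(A)\ne0$. The kernel of $A$ contains the image of
$z(A):\Delta(\lm)\to\Delta(\lm)^w$. By Lemma~\ref{ideal}, there is a
nonzero element of $\Lambda_1$ of the form
$\nu=\sum_{l=1}^ny_l\,z_i(A)\,y'_l$, where $y_l,y'_l\in\Lambda$.
Comparing ranks on $\Delta(\lm)$, we get
$$
\dim\ker A\ge\rk z_i(A)\ge\frac1n\rk\nu,\qquad\text{so}\qquad
\kappa_\lm(A)\ge\frac{1-\kappa_\lm(\nu)}n.
$$
For $\lm=2k\rho$, the right-hand side tends to $1/n$ by
Corollary~\ref{scalar}. Thus this open set contains no thin matrix, and
any constant works for it.
\end{proof}

Theorems~\ref{A} and~\ref{B} now follow from Lemmas~\ref{redA}
and~\ref{redB}.

\section{Appendix: List of Notations}\label{notations}

\noindent
\begin{tabular}{p{2.5cm}p{9.3cm}}
$X^+$ & dominant weights in the root lattice;\\[3pt]
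$\Delta(\lm)$, $e^+_\lm$ & Weyl module and its highest weight vector;\\[3pt]
$m(\lm)$ & least nonzero coordinate of $\lm$;\\[3pt]
$S_k(N)$, $T_n$ & cusp forms for $\Gamma_0(N)$ and Hecke operators;\\[3pt]
$M_\lm$, $\He$ & algebraic modular forms and their Hecke algebra;\\[3pt]
$\kappa_\lm(A)$ & dimension of the kernel of $A$ divided by
$\dim\Delta(\lm)$;\\[3pt]
$\F$, $\K$ & algebraic closure of $\Q_p$ and Gauss completion of
$\F(x)$;\\[3pt]
$H$, $H_h$ & $G(\Z_p)$ and its congruence subgroups;\\[3pt]
$\Lambda$, $\Lambda_1$ & Iwasawa algebras of $H$ and $H_1$ over $\F$;\\[3pt]
$\nabla(\lm)$ & $\Delta(\lm)^*$ as a space of polynomials,
Section~\ref{twisting};\\[3pt]
$\xi_g$, $j_\lm(g)$ & displacement and twisting factor,
Section~\ref{twisting};\\[3pt]
$\|\phi\|$, $\lead(\phi)$ & norm and leading exponent,
Section~\ref{staircases};\\[3pt]
$\widetilde W$, $\St(W)$ & span of Taylor expansions and staircase,
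Section~\ref{staircases};\\[3pt]
$W(\nu,\lm)$ & kernel of the transpose of $\nu$ on $\nabla(\lm)$.
\end{tabular}

\end{document}
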